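\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\H{\mathbb{H}}
\def\T{\mathbb{T}}
\def\cc{\mathbf{c}}
\def\eps{\varepsilon}
\def\d{\mathrm{d}}
\def\t#1{\widetilde{#1}}
\def\DD{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{A continuum of SLE scaling limits for an unregularised Laplacian growth model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ALE$(0,\eta)$ model of planar aggregation with slit particles and no regularisation. We take $\eta$ negative, so that growth favours places of low harmonic measure. For every $-2<\eta<-1$ we prove that the small-particle limit is a Schramm--Loewner evolution SLE$_\kappa$. The parameter $\kappa=\kappa(\eta)$ is positive and continuous, and it is not constant: as $\eta\downarrow-2$,
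\[
\kappa(\eta)=4+(0.1188\ldots)(\eta+2)+o(\eta+2).
\]
A single particle shape therefore produces a whole interval of SLEs.

We also prove that for $-1<\eta\le0$ every scaling limit is driven by a measure with a positive density. The SLE phase, which Higgs discovered for $\eta<-2$, thus ends exactly at $\eta=-1$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Conformal aggregation}

Hastings and Levitov \cite{HL} proposed building planar clusters by composing conformal maps, one for each particle. This gives isotropic analogues of diffusion-limited aggregation and related lattice models. A central question about these models is which macroscopic shapes, and especially which random ones, appear when the particles are small.

\begin{definition}
Let $\Delta=\{|z|>1\}\cup\{\infty\}$ and $\T=\partial\Delta$. For a capacity $\cc>0$, let $f$ be the conformal map from $\Delta$ onto a slit domain $\Delta\setminus(1,1+d]$ with $f(z)=e^{\cc}z+O(1)$ at infinity. Given angles $\theta_1,\theta_2,\dots$, put
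\[
f_n(z)=e^{i\theta_n}f(e^{-i\theta_n}z),\qquad \Phi_n=f_1\circ\dots\circ f_n .
\]
The $n$th \emph{cluster} $K_n$ is the complement of $\Phi_n(\Delta)$.
\end{definition}

The base of the slit has two preimages under $f$, the \emph{basepoints} $e^{\pm i\beta}$. Here $\cos(\beta/2)=e^{-\cc/2}$, so $\beta\sim2\cc^{1/2}$.

\subsection{Aggregate Loewner evolution}

The following model is due to Sola, Turner and Viklund \cite{STV}.

\begin{definition}
In ALE$(0,\eta)$ with regularisation $\sigma\ge0$, the angle $\theta_1$ is uniform and the conditional density of $\theta_{n+1}$ given the earlier angles is
\[
h_{n+1}(\theta)=Z_n^{-1}\,|\Phi_n'(e^{\sigma+i\theta})|^{-\eta},
\]
where $Z_n$ is the normalising factor. The model is \emph{unregularised} if $\sigma=0$.
\end{definition}

The unregularised model is well defined for $-2<\eta\le0$ (Lemma \ref{lem:marks}).

For $\eta=0$ the limit as $\cc\to0$ is a disc \cite{NT}. Norris, Silvestri and Turner \cite{NST1,NST2} proved the same for all $\eta<1$ when $\sigma\ge\cc^{a}$ with $a<1/2$, so that individual particles are smoothed out. When $\sigma$ is small enough for particles to be seen, limits with $\eta\neq0$ are known in two ranges. For $\eta>1$ the limit is a straight slit \cite{STV}, and it is the Laplacian path model if one starts from several slits \cite{Higgs2}. For $\eta<-2$ and $0<\sigma\le\cc^{2^{2^{1/\cc}}}$, Higgs \cite{Higgs} proved convergence to SLE$_4$.

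In both ranges the unregularised density is not integrable, and this forces each attachment distribution to be nearly atomic from the second particle onwards. For $-2<\eta<1$ the second particle is spread over the whole circle. On that basis \cite{Higgs} places the phase transition at $\eta=-2$, and does not expect an SLE limit beyond it.

\subsection{Our results}

We show that the SLE phase extends to $\eta=-1$, and that $\kappa$ varies in the new range. Throughout, $T>0$ is fixed, $N=\lfloor T/\cc\rfloor$, and
\begin{equation}\label{eq:sigma}
0\le\sigma\le\exp(-3^N).
\end{equation}
For small $\cc$ this covers both the unregularised model and the regularisation of \cite{Higgs}. We take $\theta_{n+1}-\theta_n\in(-\pi,\pi]$ and write $\xi^\cc_t=\theta_{\lfloor t/\cc\rfloor+1}$.

\begin{proposition}\label{prop:driver}
There is a continuous function $\kappa\colon(-2,-1)\to(0,\infty)$ with the following property. Let $-2<\eta<-1$ and $t_\cc=\cc^{1/6}$. Then, as $\cc\to0$,
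\[
\big(\xi^\cc_{t\vee t_\cc}-\xi^\cc_{t_\cc}\big)_{t\le T}\longrightarrow\big(\sqrt{\kappa(\eta)}\,B_t\big)_{t\le T}
\]
in distribution in the Skorokhod space $D[0,T]$, where $B$ is a standard Brownian motion.
\end{proposition}

An initial interval has to be omitted, because the first particles land all around the circle. They do not affect the limiting cluster.

\begin{theorem}\label{thm:main}
For $-2<\eta<-1$, the clusters $(K_{\lfloor t/\cc\rfloor})_{t\le T}$ converge in distribution, in the Carath\'eodory sense, to radial $\mathrm{SLE}_{\kappa(\eta)}$ in $\Delta$ started from a uniform point of $\T$.
\end{theorem}

\begin{theorem}\label{thm:kappa}
As $\eta\downarrow-2$ we have $\kappa(\eta)=4+I\,(\eta+2)+o(\eta+2)$, where
\[
I=\frac{106}{25}\log2-\frac{63}{50}\log3-\frac7{10}-\frac4{\sqrt7}\arctan\frac{\sqrt7}5=0.1188\ldots
\]
In particular, the range of $\kappa$ contains an interval $(4,\kappa_0)$ with $\kappa_0>4$.
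\end{theorem}

Since SLE$_\kappa$ is not simple for $\kappa>4$ \cite{RS}, particles of zero width can have self-touching limits. Our last result shows that the threshold $-1$ is sharp.

\begin{theorem}\label{thm:sharp}
For $-1<\eta\le0$, the driving measure of every subsequential limit of the clusters almost surely has a density on $\T\times[0,T]$ which is square integrable and positive almost everywhere. In particular, no such limit is an SLE or has a driving function at all.
\end{theorem}

\begin{remark}
We do not treat the two values $\eta=-2$ and $\eta=-1$. We expect the limit in Theorem \ref{thm:sharp} to be a disc, but do not prove this.
\end{remark}

\subsection{Loewner's equation and the Schramm--Loewner evolution}\label{sec:loewner}

A \emph{driving measure} $m_t(\d u)\,\d t$ on $\T\times[0,T]$, with each $m_t$ a probability measure, defines conformal maps $\varphi_t$ of $\Delta$ by
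\[
\varphi_0(z)=z,\qquad \partial_t\varphi_t(z)=z\varphi_t'(z)\int_\T\frac{z+u}{z-u}\,m_t(\d u).
\]
The clusters are the complements of the sets $\varphi_t(\Delta)$. If $m_t$ is the point mass at $e^{i\xi_t}$, we call $\xi$ the \emph{driving function}. The function $\xi^\cc$ gives $\varphi_{n\cc}=\Phi_n$, and the function $\xi_0+\sqrt\kappa B$ defines radial SLE$_\kappa$.

Carath\'eodory convergence means locally uniform convergence of $(t,z)\mapsto\varphi_t(z)$. The clusters determine the driving measure, and their Carath\'eodory convergence is equivalent to weak convergence of the driving measures \cite[Theorem 1.1]{MS}.

\subsection{Structure of paper}

For $\eta<-1$, adding a particle can only increase the attachment weight of the existing boundary. After some preparation in Section \ref{sec:distortion}, we use this in Section \ref{sec:condense} to show that growth condenses spontaneously. After $N^{3/4}$ steps, $\theta_{n+1}$ is always extremely close to $\theta_n\pm\beta$, because particles attach at the bottom of one very deep fjord. As in \cite{Higgs}, the depth comes from composing square-root singularities.

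In contrast to \cite{Higgs}, the signs are not asymptotically independent. They depend on the random shape of the bottom of the fjord. Section \ref{sec:fjord}, the main part of the paper, studies a Markov chain of univalent functions which describes this shape and does not involve $\cc$. We show that its signs mix rapidly. The coupling we use is in the spirit of asymptotic coupling \cite{HMS}.

Section \ref{sec:proof} compares the ALE with this chain and proves Proposition \ref{prop:driver} and Theorem \ref{thm:main}. Theorems \ref{thm:kappa} and \ref{thm:sharp} are proved in Sections \ref{sec:kappa} and \ref{sec:sharp}. We take $\sigma=0$ everywhere except in Lemma \ref{lem:sigma}, which reduces \eqref{eq:sigma} to this case.

\subsection{Table of notation}

\begin{center}
\begin{tabular}{ll}
$\nu,\ \gamma,\ \eps,\ \mu$ & $\nu=-\eta$,\quad $\gamma=\nu-1$,\quad $\eps=2-\nu$,\quad $\mu=2-\eps/2$\\
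$b,\ \lambda,\ y_*$ & $b=\tan(\beta/2)=\sqrt{e^\cc-1}\asymp N^{-1/2}$,\quad $\lambda=4b$,\quad $\sinh(y_*/2)=b$\\
$\H,\ B(z,r)$ & the upper half-plane, and the disc of centre $z$ and radius $r$\\
$\DD_I$ & the disc with diameter $I\subset\R$, or $\{\re z\in I\}$ if $I$ is a half-line\\
$r_\pm$ & $r_+(z)=\sqrt z$ and $r_-(z)=i\sqrt z$, mapping $\H$ onto its two quadrants\\
$A$ & a large constant, which may change from line to line\\
$\lesssim,\ \asymp$ & inequality and equality up to constant factors
\end{tabular}
\end{center}

Unless we say otherwise, constants depend on $\nu$ and $T$, and $\cc$ is sufficiently small.

\section{Distortion near the boundary}\label{sec:distortion}

We use three classical tools.

\emph{Koebe's theorems} \cite{Pom}. If $\varphi$ is univalent on $B(z,r)$, then $\varphi'(w)/\varphi'(z)=\exp O(|w-z|/r)$ for $|w-z|\le r/2$, and the image contains $B(\varphi(z),r|\varphi'(z)|/4)$. If $\varphi$ is univalent on $\H$, then $|\varphi''/\varphi'|\le3/\im z$, so $\log|\varphi'|$ is Lipschitz in the hyperbolic metric.

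\emph{Carleson's theorem} \cite[Chapter II]{Gar}. Let $\psi$ belong to the Hardy space $H^q$ of a disc or half-plane. Consider a curve in the domain whose length in every disc is at most a constant times the radius. Then the integral of $|\psi|^q$ along the curve is at most a constant times its integral along the boundary.

\emph{Chernoff's bounds.} If $m$ adapted $[0,1]$-valued variables have conditional means at least $u$, their sum is at least $mu/2$ except with probability $e^{-mu/8}$. If the means are at most $u$, the sum is at most $2mu$ except with probability $e^{-mu/3}$.

The next fact is familiar from one-dimensional dynamics \cite{dMvS}.

\begin{lemma}\label{lem:schwarz}
Suppose a univalent map $G\colon\H\to\H$ extends to a homeomorphism between open intervals $I,I'\subsetneq\R$. Then it extends univalently to $\DD_I$, and $G(\DD_I)\subset\DD_{I'}$.
\end{lemma}

\begin{proof}
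By reflection, $G$ maps $(\C\setminus\R)\cup I$ univalently into $(\C\setminus\R)\cup I'$. In the first of these domains, $\DD_I$ is the set of points within a certain universal hyperbolic distance of $I$. Now apply the Schwarz--Pick lemma.
\end{proof}

The law of the ALE is invariant under reflection, so we may measure angles clockwise. Put $\Psi_n(\zeta)=\Phi_n(e^{-i\zeta})$ for $\zeta\in\H$. The explicit formula for $f$ (see \cite{STV}) gives
\begin{equation}\label{eq:F}
\Psi_{n+1}(\theta_{n+1}+\zeta)=\Psi_n(\theta_{n+1}+F(\zeta)),\qquad \cos\tfrac{F(\zeta)}2=e^{\cc/2}\cos\tfrac\zeta2 .
\end{equation}
Here $F$ maps $\H$ onto $\H$ with the slits $2\pi\Z+(0,iy_*]$ removed. Equivalently,
\begin{equation}\label{eq:F2}
\sin^2\tfrac{F(\zeta)}2=e^\cc\big(\sin^2\tfrac\zeta2-\sin^2\tfrac\beta2\big)=e^\cc\sin\tfrac{\zeta-\beta}2\sin\tfrac{\zeta+\beta}2 .
\end{equation}

We record the possible singularities of $\Psi_n$ in a periodic set of \emph{marks} $\t M_n\subset\R$. Let $\t M_0=2\pi\Z$. Let $\t M_{n+1}-\theta_{n+1}$ consist of $\{0,\pm\beta\}+2\pi\Z$ together with $F^{-1}(\t M_n-\theta_{n+1})$. There are at most $3n+1$ points of $\t M_n$ in each period, and almost surely $\theta_{n+1}\notin\t M_n$.

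\begin{lemma}\label{lem:marks}
For each component $I$ of $\R\setminus\t M_n$, the map $\Psi_n$ extends univalently to $\DD_I$. Near a mark $a$ we have $\Psi_n'(\zeta)=O(|\zeta-a|^{-1/2})$, so $\Phi_n'\in H^q$ for all $q<2$. For $n\le N+1$,
\begin{equation}\label{eq:crude}
|\Psi_n'(\theta)|\lesssim1/\dist(\theta,\t M_n),\qquad\theta\in\R.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $n$ in \eqref{eq:F}. For intervals which $F$ maps into $\R$, the extension comes from Lemma \ref{lem:schwarz}. On $\DD_{(0,\beta)}$, the right side of \eqref{eq:F2} is small and injective, and it avoids $[0,\infty)$. Hence $F$ maps this disc univalently into a small subset of $\H$, on any translate of which $\Psi_n$ is injective. The interval $(-\beta,0)$ is treated in the same way.

The bound near marks follows by the same induction, because $\theta_{n+1}$ is not a mark of $\Psi_n$. Finally let $\delta=\dist(\theta,\t M_n)\le\pi$. The map $\Psi_n$ is bounded on $\{0<\im\zeta\le\pi\}$ by a constant depending on $T$. So Koebe's theorem and Cauchy's estimate give $|\Psi_n'(\theta)|\asymp|\Psi_n'(\theta+i\delta/2)|\lesssim1/\delta$.
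\end{proof}

Write $Z_n(q)=\int_0^{2\pi}|\Psi_n'|^q$, so that $Z_n=Z_n(\nu)$. Subharmonicity gives $Z_n\ge2\pi$. Differentiating \eqref{eq:F} shows that $|F'|=J\circ F$, where
\[
J(w)=\big|1+b^2/\sin^2(w/2)\big|^{1/2}.
\]
The substitution $w=F(\zeta)$ now gives our basic identity: with $\theta=\theta_{n+1}$,
\begin{equation}\label{eq:weights}
Z_{n+1}(q)=\int_{-\pi}^{\pi}|\Psi_n'(\theta+x)|^qJ(x)^{q-1}\,\d x+2\int_0^{y_*}|\Psi_n'(\theta+iy)|^qJ(iy)^{q-1}\,\d y .
\end{equation}
On the real line $J\ge1$. This is why the behaviour changes at $\nu=1$.

\section{Condensation at the newest basepoints}\label{sec:condense}

In this section $1<\nu<2$, so $\nu<\mu<2$.

\subsection{Growth of the normalising factor}

\begin{definition}
The \emph{resolution} of a probability density $h$ is $\ell(h)=(\int h^{\mu/\nu})^{-\nu/(\mu-\nu)}$.
\end{definition}

By H\"older's inequality, every set $E$ of Lebesgue measure $|E|$ satisfies
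\begin{equation}\label{eq:holder}
\int_Eh\le(|E|/\ell(h))^{\eps/4}.
\end{equation}
Put
\[
\t\delta_n=\dist(\theta_{n+1},\t M_n),\quad \t p_n=\t\delta_nh_{n+1}(\theta_{n+1}),\quad\rho_n=Z_n^{-1/\gamma},\quad Y_n=\log\frac{\rho_n}{\ell(h_{n+1})},
\]
and let $n_1=\lceil N^{3/4}\rceil$.

\begin{proposition}\label{prop:growth}
With probability $1-O(N^{-2})$, the following hold for all $0\le n\le N$:
\begin{gather}
\t p_n\ge N^{-7},\qquad e^{-N^2}\rho_n\le\t\delta_n\le N^{4/\gamma}\rho_n,\label{eq:g1}\\
Y_{n+1}\lesssim(n+1)\log N,\qquad e^{-2N^2}\rho_n^2\le\rho_{n+1}\le N^A\rho_n^2.\label{eq:g2}
\end{gather}
Moreover, with the same probability, $\rho_n\le e^{-N^7}$ for all $n\ge n_1-1$.
\end{proposition}

\begin{proof}
Let $\delta=\t\delta_n\wedge b$, and split \eqref{eq:weights} at $|w|=\delta/2$. On the inner part $|\Psi_n'|$ is comparable to a constant, by Koebe's theorem. On the outer part $J\lesssim b/\delta$, and Carleson's theorem controls the vertical integral. Using also $Z_{n+1}\ge Z_n$ and $\t p_n\lesssim1$, we get
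\begin{equation}\label{eq:alestep}
Z_{n+1}(q)\lesssim(b/\delta)^{q-1}Z_n(q)\quad(q=\nu,\mu),\qquad Z_{n+1}\gtrsim\t p_n(b/\delta)^\gamma Z_n .
\end{equation}
From the definitions,
\[
Y_n=\frac\nu{\mu-\nu}\Big(\log Z_n(\mu)-\frac{\mu-1}\gamma\log Z_n\Big).
\]
The powers of $b/\delta$ cancel in this combination, so $Y_{n+1}\le Y_n+A\log(A/\t p_n)$. Hence \eqref{eq:g1} up to time $n$ implies \eqref{eq:g2} up to time $n$.

Suppose \eqref{eq:g1} holds before time $n$, and write $\delta(\theta)=\dist(\theta,\t M_n)$. By \eqref{eq:crude}, the set $\{\delta(\theta)\ge r\}$ has $h_{n+1}$-mass $O(N(\rho_n/r)^\gamma)$. This is $O(N^{-3})$ for $r=N^{4/\gamma}\rho_n$. Since $Y_n\lesssim N\log N$, the set $\{\delta(\theta)<e^{-N^2}\rho_n\}$ has mass $O(N^{-3})$ by \eqref{eq:holder}. On the remaining set $\int\d\theta/\delta(\theta)\lesssim N^3$, so the part of it where $\delta h_{n+1}<N^{-7}$ has mass $O(N^{-4})$. This proves \eqref{eq:g1} and \eqref{eq:g2} by induction.

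For the last claim, let $u_n=\int_{-b}^bh_{n+1}(\theta_{n+1}+x)\,\d x$. As $J\ge2$ on $[-b,b]$, identity \eqref{eq:weights} gives $\log(Z_{n+1}/Z_n)\gtrsim u_n$. Divide the circle into $O(1/b)$ arcs of length at most $b$. The conditional mean of $u_n$ is at least the sum of the squares of their masses, which is $\gtrsim b$. By Chernoff's bound, $\log Z_n\gtrsim N^{1/6}$ at time $n=\lceil N^{2/3}\rceil$, except with probability $O(N^{-2})$. From then on, \eqref{eq:g2} gives $\log Z_{n+1}\ge\frac32\log Z_n$, and the claim follows.
\end{proof}

\subsection{Local coordinates}

For $j\ge0$, let $s_j$ be the sign of $\theta_{n_1+j+1}-\theta_{n_1+j}$, and define $x_j$ by
\begin{equation}\label{eq:local}
\theta_{n_1+j+1}=\theta_{n_1+j}+s_j\beta+\lambda x_j .
\end{equation}
We call $(s_j,x_j)$ the $j$th \emph{move}. Since $e^\cc\sin\beta=\lambda/2$, equation \eqref{eq:F2} shows that $\t r_s(z):=F(s\beta+\lambda z)/\lambda$ satisfies
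\begin{equation}\label{eq:sqrt}
\t r_s(z)=r_s(z)(1+O(z)),\qquad \t r_s'(z)=r_s'(z)(1+O(z))
\end{equation}
for small $z\in\overline\H$, uniformly in $\cc$.

\begin{definition}
Let $L=e^{N^3}$. The step from $x_j$ is \emph{regular} if the conditional law of $x_{j+1}$ gives mass at most $N^{-2}$ to $\{|x|>Lx_j^2\}$, and also to every set of Lebesgue measure at most $2x_j^2/L$.
\end{definition}

\begin{proposition}\label{prop:regular}
With probability $1-o(1)$, we have $|x_j|\le e^{-N^6}$ for $0\le j\le N-n_1$, all the steps between these moves are regular, and for each such step
\begin{equation}\label{eq:square}
L^{-1}x_j^2\le|x_{j+1}|\le Lx_j^2 .
\end{equation}
With the same probability, $\t\delta_{n_1}\ge e^{-AN^2}|x_0|$.
\end{proposition}

\begin{proof}
Let $n\ge n_1-1$, and suppose that the bounds of Proposition \ref{prop:growth} hold up to time $n$. In \eqref{eq:weights} with $q=\nu$, the points with $|w|\ge e^N\rho_n$ contribute $O((e^N\rho_n)^{-\gamma}Z_n)=O(e^{-\gamma N}Z_n^2)$. On the other hand $Z_{n+1}\ge N^{-A}Z_n^2$. So by \eqref{eq:sqrt}, writing $n=n_1+j$, we have $|x_{j+1}|\le e^{3N}\rho_n^2$ except with conditional probability $N^Ae^{-\gamma N}$.

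Basepoints are marks, so $\lambda|x_j|\ge\t\delta_n$. Together with \eqref{eq:g1} and \eqref{eq:g2}, these bounds give, for $j\ge0$,
\[
\log|x_j|=\log\rho_n+O(N^2),\qquad \t\delta_n\ge e^{-AN^2}|x_j|,\qquad\ell(h_{n+2})\ge e^{-AN^2}x_j^2 .
\]
Regularity follows from the tail bound above and \eqref{eq:holder}. A regular step violates \eqref{eq:square} with probability at most $2N^{-2}$.
\end{proof}

\section{The deepest fjord}\label{sec:fjord}

In this section $1<\nu<2$, and \emph{constants depend only on a positive lower bound for $\gamma$}. We keep track of $\eps$ because Section \ref{sec:kappa} needs it.

An event depending on $n$ holds \emph{with overwhelming probability} (w.o.p.) if, for each $q$, there is a constant $A_q$ such that the event fails with probability at most $n^{-q}$ whenever $n\ge(2/\eps)^{A_q}$. A quantity with such a bound is \emph{overwhelmingly small}. In the proofs we therefore assume that $n$ exceeds a large power of $2/\eps$.

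\subsection{A limiting Markov chain}

\begin{definition}
A \emph{fjord} is a univalent function $\varphi$ on $\H$ together with a finite set of marks $M\subset\R$ containing $0$, such that:
\begin{itemize}
\item $\varphi$ extends univalently to $\DD_I$ for each component $I$ of $\R\setminus M$;
\item in $\H$ we have $\varphi'(z)=O(|z-a|^{-1/2})$ near each $a\in M$, and $\varphi'(z)=O(|z|^{-u})$ near $\infty$ for some $u>1/\nu$.
\end{itemize}
We write
\[
Z=\int_\R|\varphi'|^\nu,\quad h=|\varphi'|^\nu/Z,\quad\ell=\ell(h),\quad\delta(x)=\dist(x,M),\quad p(x)=\delta(x)h(x).
\]
A \emph{state} is a triple $X=(\varphi,M,x)$ with $x\in\R\setminus M$. We put $\Gamma=\log(\delta(x)/\ell)$, and define the \emph{size} of $X$ by
\[
|X|=\max\{\#M,\ \Gamma,\ \eps^{-1}\log(1/p(x))\}.
\]
\end{definition}

For any fjord, $\varphi'\in H^\nu\cap H^\mu$, $\delta(x)\le|x|$, and $p(x)\lesssim1$ by Koebe's theorem.

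Cutting along the vertical line above $x$ gives two new functions. For $s=\pm$, let
\[
\varphi^s(z)=\varphi(x+r_s(z)),\qquad M^s=\{0\}\cup\{s(a-x)^2:a\in M,\ s(a-x)>0\}.
\]
Each is a fjord. Indeed, $r_s$ maps the half-plane $\{s\re z<0\}$ univalently into $\H$, and Lemma \ref{lem:schwarz} deals with the other intervals. The exponent $u$ becomes $(1+u)/2$. Write $Z^s=\int_\R|(\varphi^s)'|^\nu$.

\begin{definition}
The \emph{fjord chain} jumps from $(\varphi,M,x)$ to $(\varphi^s,M^s,x')$, where the move $(s,x')$ has density $|(\varphi^s)'(x')|^\nu/(Z^++Z^-)$.
\end{definition}

We denote its states by $X_j=(\varphi_j,M_j,x_j)$ and its moves by $(s_j,x_j)$, $j\ge1$. The quantities $\delta_j,p_j,\ell_j,\Gamma_j$ are those of $X_j$.

The chain has two symmetries. Dilating the initial coordinate by $t$ multiplies $x_j$ by $t^{2^j}$, and leaves the signs, the $p_j$ and the sizes unchanged. Reflecting the initial state reverses all the signs.

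\begin{lemma}\label{lem:step}
For a state $X$, write $\delta=\delta(x)$ and $p=p(x)$, and let $\ell^s$ be the resolution of $\varphi^s$. Then
\begin{gather}
\eps^{-1}p\,\delta^{-\gamma}Z\lesssim Z^s\lesssim\eps^{-1}\delta^{-\gamma}Z,\label{eq:Zs}\\
\P(|x'|>R\delta^2)\lesssim R^{-\gamma/2}/p,\label{eq:tail}\\
\ell^s\ge(p/A)^{4/\eps}\delta\ell,\qquad\delta\ge(p/A)^{4/\eps}\ell.\label{eq:res}
\end{gather}
\end{lemma}

\begin{proof}
The substitution $w=r_s(z)$ gives
\begin{equation}\label{eq:sub}
\int_\R|(\varphi^s)'|^q=\int_{s\R_+\cup\, i\R_+}|\varphi'(x+w)|^q\,|2w|^{1-q}\,|\d w|.
\end{equation}
Let $q$ be $\nu$ or $\mu$. By Koebe's theorem, the part with $|w|<\delta/2$ is comparable to $\eps^{-1}\delta^{2-q}|\varphi'(x)|^q$, and $\delta|\varphi'(x)|^q\lesssim\int|\varphi'|^q$. By Carleson's theorem, the part with $|w|\ge r$ is $O(r^{1-q}\int|\varphi'|^q)$.

This proves \eqref{eq:Zs} and \eqref{eq:tail}, and also $\int|(\varphi^s)'|^\mu\lesssim\eps^{-1}\delta^{1-\mu}\int|\varphi'|^\mu$. Substituting into $\ell=(Z^{\mu/\nu}/\int|\varphi'|^\mu)^{2\nu/\eps}$ gives the first bound in \eqref{eq:res}. The second is \eqref{eq:holder} applied to the interval of length $\delta$ centred at $x$.
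\end{proof}

In particular,
\begin{equation}\label{eq:Gamma}
\Gamma_{j+1}\le\Gamma_j-\log\frac{\delta_j^2}{\delta_{j+1}}+\frac4\eps\log\frac A{p_j},\qquad \Gamma_j\ge-\frac4\eps\log\frac A{p_j}.
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $|X_0|\le n$ and $\Lambda=\exp(\log^2n)$. Then w.o.p., for all $0\le j\le n$,
\[
p_{j+1}\ge1/\Lambda,\qquad|x_{j+1}|\le(\Lambda/p_j)^{2/\gamma}\delta_j^2,\qquad|X_j|\le n^2.
\]
\end{lemma}

\begin{proof}
Suppose the bounds hold for all indices smaller than $j$. Each step adds at most one mark, and \eqref{eq:Gamma} gives $\Gamma_j\lesssim\eps^{-1}n\log^2n$. So $|X_j|\le n^2$.

The bound on $|x_{j+1}|$ fails with probability $O(1/\Lambda)$, by \eqref{eq:tail}. By \eqref{eq:holder}, w.o.p.\ $\delta_{j+1}\ge e^{-n}\ell_{j+1}$. By \eqref{eq:res}, the ratio of this upper bound to this lower bound is at most $e^{n^2}$. Hence $\int\d x/\delta(x)\lesssim n^3$ over the points satisfying both. Those among them with $p(x)<1/\Lambda$ have probability $O(n^3/\Lambda)$.
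\end{proof}

\subsection{Heavy points}

We now show that the weight cannot stay thinly spread. If it is spread over many intervals, a cut erases many marks. If it is spread over many scales in one interval, a cut can greatly reduce $\Gamma$. Neither can happen often.

\begin{proposition}\label{prop:heavy}
Fix $\vartheta\in(0,1)$, on which the constants may depend. If $|X_0|\le n$, then w.o.p.\ $p_j\ge n^{-\vartheta}$ for all but $n^{1-\vartheta/20}$ of the times $1\le j\le n$.
\end{proposition}

\begin{proof}
Let $t=n^{-\vartheta/10}$. Given the past and $s_j$, the point $x_j$ has the density $h$ of $\varphi_j$. Let $m_j$ be the restriction of its law to $\{p(x)<t^{10}\}$. By Chernoff's bound, w.o.p.\ there are at most $2tn$ times at which $m_j(\R)\le t$ and $p_j<t^{10}$. It remains to count the times with $m_j(\R)>t$. Divide $\R$ into \emph{pieces} at the marks and at the midpoints between consecutive marks.

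\emph{Type 1: every piece has $m_j$-mass at most $t^3$.} With conditional probability at least $t/2$, the point $x_j$ has $m_j$-mass at least $t/4$ on each side. It then has at least $t^{-2}/10$ marks on each side, and the next step erases that many. Only $O(n)$ marks are ever present or created, so this happens $O(t^2n)$ times. By Chernoff's bound, w.o.p.\ there are $O(tn)$ times of type 1.

\emph{Type 2: some piece has $m_j$-mass greater than $t^3$.} Let $a$ be the mark at one end of this piece. Split the piece into intervals $I_1,I_2,I_3$ of equal $m_j$-mass, in order of distance from $a$. The density of $m_j$ on the piece is at most $t^{10}/|x-a|$. So the distances from $a$ to the two ends of $I_2$ have ratio at least $\exp(t^{-7}/3)$.

With probability at least $t^3/3$ we have $x_j\in I_3$, and then $I_1$ lies within distance $\delta_j=|x_j-a|$ of $x_j$. By \eqref{eq:sub} and \eqref{eq:Zs}, the next move satisfies $x_j+r_{s_{j+1}}(x_{j+1})\in I_1$ with probability $\gtrsim\eps t^3$. Call this a \emph{drop}. After a drop, $x_{j+1}$ is within $2\delta_j^2\exp(-t^{-7}/3)$ of the image of $a$. Therefore
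\[
\log(\delta_j^2/\delta_{j+1})\ge t^{-7}/4 .
\]

On the event of Lemma \ref{lem:apriori}, the sum of $\log(\delta_j^2/\delta_{j+1})$ over $j\le n$ is at most $A\eps^{-1}n\log^2n$, by \eqref{eq:Gamma}. The sum of the negative parts obeys the same bound, since $\delta_{j+1}\le|x_{j+1}|$. So there are $O(t^7\eps^{-1}n\log^2n)$ drops.

Each time of type 2 produces a drop within two steps with conditional probability $\gtrsim\eps t^6$. Apply Chernoff's bound to odd and even times separately. It shows that w.o.p.\ there are $O(t\eps^{-2}n\log^2n)$ times of type 2. The three counts add up to less than $t^{1/2}n$.
\end{proof}

\subsection{Zigzags and loss of memory}

Fix the moves up to time $m$ and a sign $s_{m+1}$. The \emph{backward orbit} of $z\in\overline\H$ is defined by $z_{m+1}=z$ and $z_j=x_j+r_{s_{j+1}}(z_{j+1})$. By the chain rule,
\begin{equation}\label{eq:chain}
|\varphi_{m+1}'(z)|=|\varphi_0'(z_0)|\prod_{j=1}^{m+1}|4z_j|^{-1/2}.
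\end{equation}
For any $Q\ge1$, backward induction shows that
\begin{equation}\label{eq:orbit}
|z|\le Qx_m^2\ \text{ and }\ |x_{i+1}|\le Qx_i^2\ \ (j\le i<m)\quad\Longrightarrow\quad|z_j|\le4Q|x_j| .
\end{equation}

Call $j\ge1$ a \emph{turn} if $s_jx_j<0$ and $s_{j+1}=-s_j$. At a turn, $x_j$ and $\re r_{s_{j+1}}$ have the same sign. Hence $|z_j|\ge\max(|x_j|,|z_{j+1}|^{1/2})$ and $s_j\re z_j<0$. It follows that $r_{s_j}(z_j)$ lies in the sector
\[
V=\{w:|\re w|\le\im w\}.
\]
The hyperbolic derivative of $\sqrt z$ is $\cos(\frac12\arg z)$. So at a turn, the map $z_{j+1}\mapsto z_{j-1}$ contracts the hyperbolic metric of $\H$ by a factor of at most $2^{-1/2}$ everywhere.

\begin{definition}
Fix $k\ge2$, depending only on the lower bound for $\gamma$, such that $2^{4-k}\le\gamma$. Let $R\ge1$, and dilate a state $X_0$ so that $\delta_0=R$. Its next $k$ moves form an \emph{$R$-zigzag} if $s_j=(-1)^{j+1}$ and $-s_jx_j\in[1,2]$ for $1\le j\le k$.
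\end{definition}

\begin{lemma}\label{lem:zigzag}
Each move of an $R$-zigzag has transition density $\gtrsim\eps^kp_0R^{-\eps}$. After the zigzag, $p_k\gtrsim\eps$ and $|X_k|\le n_*:=(2/\eps)^A$, whatever $X_0$ and $R$ were.
\end{lemma}

\begin{proof}
Since $\delta_0\ge1$ and $r_{s_1}(x_1)\in i[1,\sqrt2]$, Koebe's theorem gives $|\varphi_1'(x_1)|\asymp|\varphi_0'(x_0)|$. By \eqref{eq:Zs}, the first transition density is $\gtrsim\eps p_0R^{\gamma-1}=\eps p_0R^{-\eps}$. As $\delta_1=|x_1|\in[1,2]$, the same lower bound holds for $p_1$. Iterating proves the first claim.

The times $1,\dots,k-1$ are turns, so $M_k=\{0\}$. For $z=z_k\in\overline\H$, we have $|z_j|\asymp(1+|z|)^{2^{j-k}}$ when $1\le j<k$. Also $w=z_0-x_0$ lies in $V$, with $|w|\asymp(1+|z|)^{2^{-k}}$. Koebe's theorem in $\H$ gives
\[
|w|^{-3}\lesssim|\varphi_0'(x_0+w)/\varphi_0'(x_0+i)|\lesssim|w|^3 .
\]
By \eqref{eq:chain}, therefore,
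\[
|\varphi_k'(z)|\lesssim|\varphi_k'(x_k)|\,|z|^{-1/2}(1+|z|)^{-1/2+2^{2-k}} .
\]
Our choice of $k$ ensures that $\nu(1-2^{2-k})\ge1+\gamma/2$. So for $q=\nu,\mu$,
\[
|\varphi_k'(x_k)|^q\lesssim\int|\varphi_k'|^q\lesssim\eps^{-1}|\varphi_k'(x_k)|^q .
\]
Thus $p_k\gtrsim\eps$ and $\Gamma_k\lesssim\eps^{-1}\log(2/\eps)$.
\end{proof}

We enlarge the exponent in $n_*$ so that the explicit states
\begin{equation}\label{eq:explicit}
(\log(1+\sqrt z),\{0\},x),\qquad e^{-1/\eps}\le|x|\le1,
\end{equation}
also have size at most $n_*$. These states have $p\gtrsim\eps$.

To couple two chains, divide time into blocks of length $k$. At the start of each block, dilate both states so that $\delta=R$. Then couple each of the next $k$ moves maximally. We say that the chains are \emph{aligned} when they have just performed the same $R$-zigzag.

\begin{lemma}\label{lem:align}
Suppose that both initial states have size at most $n$, and that $R^\eps\le n^{1/8k}$. Then w.o.p.\ the chains are aligned at least $\sqrt n$ times by time $n$. In particular, a chain with $|X_0|\le n$ w.o.p.\ makes at least $\sqrt n$ turns, and visits a state of size at most $n_*$, during the times $1,\dots,n$.
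\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:heavy} with $\vartheta=1/8k$. It shows that w.o.p.\ both chains have $p\ge n^{-1/8k}$ at the start of at least $n/2k$ blocks. By Lemma \ref{lem:zigzag}, such a block ends in alignment with conditional probability $\gtrsim\eps^{k^2}n^{-1/4}$. Now use Chernoff's bound.
\end{proof}

\begin{lemma}\label{lem:stay}
Let two chains be aligned at time $k$. Continue to couple each move maximally, with no further dilations, and let $\tau$ be the first time that their moves differ. Then $\P(n<\tau<\infty)$ is overwhelmingly small, uniformly in $R$. If $R\ge\exp(\log^3n)$, then so is $\P(\tau<\infty)$.
\end{lemma}

\begin{proof}
Let $Q=\Lambda^{4/\gamma}$. By Lemmas \ref{lem:apriori} and \ref{lem:zigzag}, w.o.p.\ each chain satisfies $|x_{j+1}|\le Qx_j^2$ for $1\le j\le n$. Suppose that the chains agree, and obey these bounds, up to a time $m\in[k,n]$. We distinguish the second chain by a hat.

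By \eqref{eq:chain}, the ratio of the two densities for the next move $(s,z)$ is a constant multiple of $e^{\nu U(w)}$, where
\[
U(w)=\log\big|\varphi_0'(x_0+w)/\widehat\varphi_0'(\widehat x_0+w)\big|,\qquad w=r_{s_1}(z_1).
\]
Let $\omega$ be the oscillation of $U(w)$ over both signs $s$ and all real $|z|\le Qx_m^2$. The total variation distance between the two moves is at most $\nu\omega$ plus the two probabilities that $|z|>Qx_m^2$. The expectations of these two probabilities are overwhelmingly small. We bound $\omega$ in two ways.

First, let $t$ be the number of turns before $m$, and let $j$ be the last of them. By \eqref{eq:orbit}, $|x_j|\le|z_j|\le4Q|x_j|$. Since $r_{s_j}(z_j)\in V$, this point ranges over a set of hyperbolic diameter $O(\log Q)$. All but at most two of the turns contract that set on its way to $w$, and $U$ is hyperbolically Lipschitz. So
\[
\omega\lesssim2^{-t/2}\log Q .
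\]
For $m=n$, Lemma \ref{lem:align} gives $t\gtrsim\sqrt n$ w.o.p. Thus $\P(\tau=n+1)$ is overwhelmingly small. Summing over $n$ proves the first claim.

Second, \eqref{eq:orbit} gives $|w|\le(8Q)^{1/2}$. Both initial functions are univalent on discs of radius $R$ about their initial points. So if $R\ge\exp(\log^3n)$, Koebe's theorem gives $\omega\lesssim Q^{1/2}/R$ for every $m\le n$. Hence $\P(\tau\le n)$ is overwhelmingly small too.
\end{proof}

\begin{proposition}\label{prop:forget}
Two chains with initial sizes at most $n$ can be coupled so that w.o.p.\ their signs agree at all times $j\ge2n$. Also, if $|X_0|\le n_*$, then $\sup_j\P(|X_j|>n)$ is overwhelmingly small.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:stay}, we can choose $R=\exp(A\log^3(2/\eps))$ so that $\P(\tau<\infty)\le1/2$. Note that $R^\eps\lesssim1$. Run the block coupling until the chains are aligned, then run the coupling of Lemma \ref{lem:stay}, and start again whenever it fails.

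The first alignment occurs by time $n$ w.o.p. If an attempt fails, then w.o.p.\ it fails within $n^{1/5}$ steps. By Lemma \ref{lem:apriori} the sizes are then at most $n^{2/5}$, so the chains realign within $n^{2/5}$ further steps. There are at most $\sqrt n$ failures, except with probability $2^{-\sqrt n}$. This proves the first claim.

For the second, decompose the event $|X_j|>n$ according to the last time $j-i\le j$ at which the size was at most $n_*$. For $i\le\sqrt n$, use Lemma \ref{lem:apriori}. For $i>\sqrt n$, Lemma \ref{lem:align} shows that the probability of no return in $i$ steps is overwhelmingly small in $i$. Now sum over $i$.
\end{proof}

\subsection{The stationary sequence of signs}

Write $S_n=s_1+\dots+s_n$.

\begin{theorem}\label{thm:signs}
There is a stationary symmetric sequence $(s^*_j)$ of signs, whose law depends only on $\nu$, with the following properties.
\begin{enumerate}
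\item[(i)] Its strong mixing coefficient at distance $n$ is overwhelmingly small.
\item[(ii)] If $|X_0|\le n$, the total variation distance between the laws of $(s_j)_{j\ge2n}$ and $(s_j^*)_{j\ge2n}$ is overwhelmingly small.
\item[(iii)] Let $v=1+2\sum_{j\ge1}\E s_0^*s_j^*$. If $|X_0|\le n_*$, then $|\E S_n^2-vn|\le(2/\eps)^A$ for all $n$.
\item[(iv)] The number $v$ is positive and depends continuously on $\nu\in(1,2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(X_m^\circ)$ be the chain started from \eqref{eq:explicit} with $x=-1$. Apply Proposition \ref{prop:forget} to $X_0$ and $X_m^\circ$. It shows that the law of $(s_{2n+i})_{i\ge0}$ is overwhelmingly close to that of $(s^\circ_{m+2n+i})_{i\ge0}$, uniformly in $m$.

Taking $X_0=X_0^\circ$, we see that the shifted laws of $s^\circ$ are Cauchy in total variation. Their limit is stationary and satisfies (ii). It is symmetric, because (ii) also applies to reflected states. For (i), condition on the past of $X^\circ$ at time $m$, apply (ii), and let $m\to\infty$.

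If $|X_0|\le n_*$ and $i\le j$, then $\E s_is_j-\E s_i^*s_j^*$ is overwhelmingly small in $i$, by (ii). It is also overwhelmingly small in $j-i$, by conditioning on $X_i$. Summing over $i$ and $j$ gives (iii).

All these estimates are locally uniform in $\nu$. The density of any finite number of moves of $X^\circ$ is pointwise continuous in $\nu$. By Scheff\'e's lemma, each $\E s^\circ_is^\circ_j$ is continuous, and hence so is $v$.

To prove that $v>0$, fix $\nu$ and let constants depend on it. By (ii), the series $g(X)=\sum_{j\ge1}\E_Xs_j$ converges and $|g(X)|\lesssim|X|$. Along $X^\circ$, the process $G_n=S_n+g(X_n^\circ)$ is a martingale, and $g(X_n^\circ)$ is bounded in $L^2$. So $\E G_n^2/n\to v$.

For aligned states $X$ and $\widehat X$,
\[
|g(X)-g(\widehat X)|\le\sum_{j\ge1}\min\{2\P(\tau<\infty),\,Aj^{-2}\}.
\]
By Lemma \ref{lem:stay}, we can fix $R$ so large that this sum is at most $1$. By Proposition \ref{prop:forget}, there is $p_*>0$ such that $\P(p_j\ge p_*)\ge1/2$ for all $j$.

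Start two copies of the chain from the same state, with $p\ge p_*$ and $\delta=1$. By Lemma \ref{lem:zigzag} and its mirror image, they can be coupled so that the following event has probability bounded below. Their first moves have opposite signs, each with $-s_1x_1\in[1,2]$, and they then perform the same $R$-zigzag. On this event the two increments of $G$ differ by at least $2-1=1$. So the variance of $G_{j+k+1}-G_j$ is bounded below uniformly in $j$, and $v>0$.
\end{proof}

\begin{definition}
For $-2<\eta<-1$, we set $\kappa(\eta)=4v$.
\end{definition}

\section{Proof of main results}\label{sec:proof}

\subsection{Comparing the ALE with the fjord chain}

\begin{proposition}\label{prop:compare}
Let $1<\nu<2$. The ALE can be coupled with a fjord chain so that, with probability $1-o(1)$, the initial state has size at most $N^{4/5}$ and the moves of the chain equal the moves \eqref{eq:local} for $1\le j\le N-n_1$.
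\end{proposition}

\begin{proof}
\emph{The initial state.} Condition on $\theta_1,\dots,\theta_{n_1+1}$, and assume that the bounds of Section \ref{sec:condense} hold so far. Let $\zeta_*=\theta_{n_1}+s_0\beta$. The map
\[
\psi(z)=2z/(1+\sqrt{1-z^2})=z+O(z^3)
\]
sends $\H$ onto $B(0,2)\cap\H$. It continues across each of the rays $\pm(1,\infty)$ to a univalent map from $\{\pm\re z>1\}$ into a bounded subset of $\H$.

Choose $t\in[1,2]$ so that $\zeta_*\pm2\lambda t$ are at distance at least $N^{-2}$ from $\t M_{n_1}$, and set
\[
\varphi_0(z)=\Psi_{n_1}(\zeta_*+\lambda t\,\psi(z/t)).
\]
Let $M_0$ consist of $\pm t$ and the points of $(-t,t)$ which correspond to marks of $\Psi_{n_1}$. By Lemmas \ref{lem:schwarz} and \ref{lem:marks}, this is a fjord. We take $X_0=(\varphi_0,M_0,x_0)$, with $x_0$ as in \eqref{eq:local}.

For $q=\nu,\mu$ we have $\int|\varphi_0'|^q\le N^AZ_{n_1}(q)$. To see this, change variables, and use Koebe's theorem within $N^{-2}/2$ of the two corners of the half-disc and Carleson's theorem elsewhere. Since $|x_0|^3=o(\t\delta_{n_1})$, we also have
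\[
\delta_0\asymp\t\delta_{n_1}/\lambda,\qquad\delta_0|\varphi_0'(x_0)|^\nu\ge N^{-A}Z_{n_1}.
\]
Hence $p_0\ge N^{-A}$ and $\ell_0\ge N^{-A}\ell(h_{n_1+1})$. It follows that $\Gamma_0\le Y_{n_1}+A\log N\lesssim n_1\log N$, and so $|X_0|\le N^{4/5}$.

\emph{Regularity of the fjord chain.} Work on the event of Lemma \ref{lem:apriori} with $n=N$. There, \eqref{eq:res} gives $\ell_{j+1}\ge e^{-2N^2}\delta_j^2$. For $j\ge1$ it also gives $\delta_j\ge e^{-3N^2}\delta_{j-1}^2\ge e^{-AN^2}|x_j|$. For $j=0$ the last bound comes from Proposition \ref{prop:regular}. By \eqref{eq:holder} and \eqref{eq:tail}, all the steps are regular.

\emph{The coupling.} Couple the moves maximally, one at a time. Suppose that they agree up to time $m$, that the bounds of Proposition \ref{prop:regular} hold so far, and that the next step is regular for both processes. It is enough to show that the next moves are at total variation distance $O(N^{-2})$.

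Fix $s_{m+1}$ and a real $z$ with $|z|\le Lx_m^2$. Let $(z_j)$ be its backward orbit, and define $(\t z_j)$ in the same way with $\t r_s$ in place of $r_s$. By \eqref{eq:orbit}, $|z_j|\le4L|x_j|$. On $\overline\H$ we have $|r_s(z)-r_s(z')|\le|z-z'|^{1/2}$. So \eqref{eq:sqrt} gives
\[
|\t z_j-z_j|\le|\t z_{j+1}-z_{j+1}|^{1/2}+A|\t z_{j+1}|^{3/2}.
\]
By backward induction and \eqref{eq:square},
\begin{equation}\label{eq:error}
|\t z_j-z_j|\le L^4x_j^2,\qquad0\le j\le m.
\end{equation}
By \eqref{eq:F}, the ALE density at $(s_{m+1},z)$ is proportional to the $\nu$th power of
\begin{equation}\label{eq:aledensity}
|\Psi_{n_1}'(\zeta_*+\lambda\t z_0)|\prod_{j=1}^{m+1}|\t r_{s_j}'(\t z_j)| .
\end{equation}

Call $z$ \emph{exceptional} if $\dist(z_0,M_0)<|x_0|^{3/2}$, or if $|z_j|<|x_j|^{3/2}$ for some $1\le j\le m$. Suppose $z$ is not exceptional. Then $\varphi_0$ is univalent on $B(z_0,|x_0|^{3/2}/4)$. By \eqref{eq:error}, \eqref{eq:sqrt} and Koebe's theorem, each factor of \eqref{eq:aledensity} equals the corresponding factor of \eqref{eq:chain}, up to a constant and a relative error $O(L^4e^{-N^6/2})$. So on the non-exceptional points the ratio of the two densities is constant, up to a factor $1+O(N^{-2})$.

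It remains to measure the exceptional set. The forward map $z_i\mapsto s_{i+1}(z_i-x_i)^2$ is $10L|x_i|$-Lipschitz on $\{|z_i|\le4L|x_i|\}$. By \eqref{eq:square}, $\prod_{i=j}^m|x_i|\le L^Nx_m^2/|x_j|$. So the exceptional set is a union of $O(N)$ sets, each of diameter at most
\[
2(10L^2)^N|x_j|^{1/2}x_m^2
\]
for some $j$. Its measure is less than $x_m^2/L$. By regularity, this set and $\{|z|>Lx_m^2\}$ have probability $O(N^{-2})$ under both laws.
\end{proof}

\subsection{Convergence to SLE}

\begin{lemma}\label{lem:sigma}
Let $\nu\in[0,1)\cup(1,2)$, and assume \eqref{eq:sigma}. The total variation distance between the regularised and unregularised laws of $(\theta_1,\dots,\theta_{N+1})$ tends to zero.
\end{lemma}

\begin{proof}
Fix the first $n$ angles, and let $E=\{\theta:\dist(\theta,\t M_n)<\sqrt\sigma\}$. Regularising decreases $Z_n$, by subharmonicity. Off $E$, it changes $|\Phi_n'|$ by a factor $1+O(\sqrt\sigma)$. So the two laws of $\theta_{n+1}$ are at distance $O(\sqrt\sigma+\int_Eh_{n+1})$, where $h_{n+1}$ is the unregularised density. It suffices to show that $\int_Eh_{n+1}=o(1/N)$ for all $n\le N$, with probability $1-o(1)$.

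If $\nu>1$, then \eqref{eq:g2} gives $\log(1/\ell(h_{n+1}))\lesssim2^NN^2$, and we apply \eqref{eq:holder}. If $\nu<1$, then \eqref{eq:weights} and Carleson's theorem give $Z_n(1)\le A^{n+1}$. H\"older's inequality then gives $\int_Eh_{n+1}\le|E|^{1-\nu}A^{n+1}$.
\end{proof}

We use the invariance principle of Oodaira and Yoshihara \cite{OY}. Consider a bounded, centred, stationary sequence with summable strong mixing coefficients and asymptotic variance $v>0$. Then its diffusively rescaled partial sums converge in the Skorokhod space to $\sqrt vB$.

\begin{proof}[Proof of Proposition \ref{prop:driver}]
By Lemma \ref{lem:sigma}, we may take $\sigma=0$. For small $\cc$ we have $t_\cc/\cc>n_1+3N^{4/5}$. So by Proposition \ref{prop:compare} and Theorem \ref{thm:signs}(ii), the signs of the increments of $\xi^\cc$ after time $t_\cc$ can be coupled to equal $(s_j^*)$ with probability $1-o(1)$.

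By Proposition \ref{prop:regular}, the increments are $\beta s_j+O(e^{-N^6})$. Since $\beta^2/\cc\to4$, the invariance principle gives the limit $\sqrt{4v}\,B$. Positivity and continuity of $\kappa$ are Theorem \ref{thm:signs}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By rotation invariance, $\exp(i\xi^\cc_{t_\cc})$ is uniform and independent of the increments of $\xi^\cc$. The interval $[0,t_\cc]$ contributes mass $t_\cc\to0$ to the driving measure. So the driving measures converge weakly, in distribution, to that of SLE$_{\kappa(\eta)}$ from a uniform point. The theorem follows from Section \ref{sec:loewner}.
\end{proof}

\section{Dependence of $\kappa$ on $\eta$}\label{sec:kappa}

When $\eps$ is small, most of the weight of a fjord lies very close to its marks, where $\varphi$ resembles a square root. We use this to split the signs into short blocks which are almost independent.

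In this section $\eps\to0$, and constants do not depend on $\eps$. Put
\[
D=\log^4(1/\eps),\qquad Q=\exp(\log^3(1/\eps)).
\]
A quantity is \emph{negligible} if it is $O(\eps^q)$ for every $q$. Start the fjord chain from \eqref{eq:explicit} with $x=\pm e^{-D}$, the sign being uniform. By Theorem \ref{thm:signs}(iii), we can fix $n=\lceil\eps^{-A}\rceil\ge\eps^{-4}$ so that
\begin{equation}\label{eq:vn}
v=\E S_n^2/n+O(\eps^2).
\end{equation}
Fix also an integer $k_1\ge3$ with $n^2(\eps D)^{k_1}=O(\eps^2)$.

Apply Lemma \ref{lem:apriori} with horizon $\lceil\exp(\log^{5/4}(1/\eps))\rceil$. Outside an event of negligible probability,
\begin{equation}\label{eq:Q}
|x_{j+1}|\le Q\delta_j^2,\qquad j\le n+k_1 .
\end{equation}

\subsection{Growth from a corner}

The \emph{corner chain} starts from $\varphi_0=2\sqrt z$, with $M_0=\{0\}$ and $x_0=\pm1$ uniform. This $\varphi_0$ is not a fjord. However, the two functions $\varphi_0^\pm$ are fjords when $\nu>4/3$, so the transition rule makes sense. Explicitly,
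\begin{equation}\label{eq:phi1}
|\varphi_1'(z)|^2=\frac1{4|z|\,|x_0+r_{s_1}(z)|}.
\end{equation}
Use this formula for the first step and Lemma \ref{lem:apriori} afterwards. It follows that \eqref{eq:Q} also holds for the corner chain, outside an event of negligible probability. In that case $|x_j|\le e^D$ for $j\le k_1$.

Call $x_j$ \emph{deep} if $\delta_j<e^{-A_jD}$. The constants $1\le A_1<A_2<\dots$ are chosen in the next proof.

\begin{lemma}\label{lem:corner}
The corner chain has the following properties for $1\le j\le k_1$.
\begin{enumerate}
\item[(i)] Suppose that $x_1,\dots,x_{j-1}$ are not deep and have modulus at most $e^D$. Then for each $a\in M_j$ there is $\alpha_a=e^{O(D)}$ such that
\[
|\varphi_j'(z)|^2=\frac{\alpha_a}{|z-a|}\,(1+O(e^{-D}))\qquad\text{for }z\in\overline\H,\ |z-a|\le e^{D-A_jD}.
\]
\item[(ii)] The probability that none of $x_1,\dots,x_j$ is deep is $O((\eps D)^j)$.
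\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:chain}, $|\varphi_j'(z)|^2=4^{-j}\prod_{i=0}^j|z_i|^{-1}$, where $z_j=z$. Let $(a_i)$ be the backward orbit of $a$. Since $a$ is a mark, $a_m=0$ for some $m$. In this paragraph, implied constants depend only on $j$ and $A_1,\dots,A_{j-1}$. All the $|a_i|$ are at most $e^{O(D)}$, and we claim that $|a_i|\ge e^{-O(D)}$ for $i\ne m$.
\begin{itemize}
\item For $m\le i<j$, the point $a_i$ is a mark of $\varphi_i$. So $|a_i-x_i|\ge\delta_i$ and $|a_{i+1}|\ge\delta_i^2$.
\item For $i<m$, note that $a_{m-1}=x_{m-1}$. The map $z_{m-1}\mapsto z_i$ is univalent and zero-free on $B(x_{m-1},\delta_{m-1})$. Its derivative at the centre has modulus at least $e^{-O(D)}$. The claim follows from Koebe's theorem.
\end{itemize}

Now $|z_i-a_i|\le|z-a|^{2^{i-j}}$, and
\[
|z-a|=|z_m|\prod_{i=m}^{j-1}|z_i+a_i-2x_i| .
\]
Choose $A_j$ large enough. Then each factor in this product, and each $|z_i|$ with $i\ne m$, is constant up to $1+O(e^{-D})$ on the stated set.

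(ii) Let $W(\varphi)=\sup_{z\in\H}|\varphi'(z)|^\nu\im z$. We claim that $W(\varphi^s)\lesssim\delta^{-\gamma}W(\varphi)$. For $w=r_s(z)$ with $|w|\ge\delta/2$, this follows from $\im z\le2|w|\im w$. For smaller $w$, it follows from Koebe's theorem and $\nu\le2$.

Let $u_i$ be the ratio $W/Z$ for $\varphi_i$. Koebe's theorem, \eqref{eq:Zs} and \eqref{eq:phi1} give, respectively,
\[
p_i\lesssim u_i,\qquad u_{i+1}\lesssim\eps u_i/p_i,\qquad u_1\lesssim\eps .
\]
Hence $p_1\cdots p_j\lesssim\eps^j$. The joint density of the first $j$ moves is at most $\prod_{i\le j}p_i/\delta_i$. At each step, $\int\d x/\delta(x)=O(D)$ over the non-deep points with $|x|\le e^D$. Integrating proves (ii).
\end{proof}

Let $\tau$ now denote the first $j\ge1$ for which $x_j$ is deep, or $k_1$ if that is smaller.

\begin{lemma}\label{lem:blocks}
With the expectation taken for the corner chain,
\[
v=1+2\,\E[s_1s_2;\ \tau\ge2]+O(\eps^2D^2).
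\]
\end{lemma}

\begin{proof}
Say that a state is \emph{$\omega$-close to a corner} at $a\in M$ if $\log(|z-a|^{1/2}|\varphi'(z)|)$ oscillates by at most $\omega$ on $\{z\in\overline\H:0<|z-a|\le e^{D/2}|x-a|\}$. Our initial state has this property with $\omega=O(e^{-D/4})$.

Given such a state, translate and dilate it so that $a=0$ and $x=\pm1$. Couple its moves maximally with those of a corner chain, up to time $\tau$. By \eqref{eq:Q} and \eqref{eq:orbit}, apart from negligible tails only points with $|z_0|\le4Q$ matter. As in Lemma \ref{lem:stay}, the coupling fails with probability $O(\omega)$ plus a negligible term.

Except with probability $O((\eps D)^{k_1})$, the point $x_\tau$ is deep, near some mark $a'$. By Lemma \ref{lem:corner}(i) and \eqref{eq:chain}, the new state is then $(\omega+O(e^{-D}))$-close to a corner at $a'$. By the same lemma, the sign of $x_\tau-a'$ is uniform up to $O(e^{-D})$, conditionally on $\tau,s_1,\dots,s_\tau$.

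Repeat this at most $n$ times. We find that $(s_1,\dots,s_n)$ is within $O(\eps^2/n)$ in total variation of a concatenation of independent copies of the block $(s_1,\dots,s_\tau)$. These blocks are symmetric and have bounded length. So Wald's identities and \eqref{eq:vn} give
\[
v=\E S_\tau^2/\E\tau+O(\eps^2).
\]
Finally, Lemma \ref{lem:corner}(ii) gives $\P(\tau\ge2)=O(\eps D)$ and $\P(\tau\ge3)=O(\eps^2D^2)$. Therefore $\E\tau=1+O(\eps D)$ and $\E S_\tau^2=\E\tau+2\E[s_1s_2;\tau\ge2]+O(\eps^2D^2)$.
\end{proof}

\subsection{The first correction}

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
By Lemma \ref{lem:corner}(i), the deep points near a mark $a$ carry weight $(4/\eps)\alpha_a(1+O(\eps D))$. We may take $\alpha_a=\lim_{z\to a}|z-a||\varphi_j'(z)|^2$.

Cut $\varphi_1$ at a non-deep point $u$ with $|u|\le e^D$. An old mark $a$ then has coefficient $\alpha_a/(2|a-u|)$, and each of the two new marks has coefficient $|\varphi_1'(u)|^2/4$. So given $x_1=u$, and given that $x_2$ is deep, the mean of $s_2$ is $\chi(u)+O(\eps D)$, where
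\[
\chi(u)=\frac{\sum_{a\in M_1}\alpha_a/(a-u)}{|\varphi_1'(u)|^2+\sum_{a\in M_1}\alpha_a/|a-u|}.
\]

By reflection, we may take $s_1=+$ and sum over $x_0=\pm1$. For $x_0=1$, formula \eqref{eq:phi1} has a single mark, with $\alpha_0=\frac14$. For $x_0=-1$ it has two, with $\alpha_0=\frac14$ and $\alpha_1=\frac12$. These coefficients add up to $1$. So the first move has density $\frac\eps4|\varphi_1'(u)|^2(1+O(\eps D))$ at the points $u$ under consideration. It follows that
\[
\E[s_1s_2;\tau\ge2]=\frac\eps8\,I+O(\eps^2D^2),\qquad I=\sum_{x_0=\pm1}\ \mathrm{p.v.}\!\int_\R2|\varphi_1'(u)|^2\chi(u)\,\d u .
\]
By Lemma \ref{lem:blocks}, $\kappa=4v=4+I\eps+O(\eps^2D^2)$.

To evaluate $I$, substitute $u=\pm t^2$. The term $x_0=1$ is
\[
\int_0^\infty\Big(\frac1{1+\sqrt{1+t^2}}-\frac1{2+t}\Big)\frac{\d t}t=\frac14 .
\]
For $x_0=-1$, use cut-offs $d_0$ at $t=0$ and $d_1$ at $t=1$. Up to $o(1)$, the ranges $0<u<1$, $u>1$ and $u<0$ contribute
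\begin{align*}
\int_{d_0}^{1-d_1}\frac{(3t^2-1)\,\d t}{t(1-t)(t^2+t+2)}&=\tfrac12\log\frac{d_0}{d_1}+\tfrac12\log2-\frac4{\sqrt7}\arctan\frac{\sqrt7}5,\\
-\int_{1+d_1}^\infty\frac{(3t^2-1)\,\d t}{t^2(t-1)(3t+1)}&=\tfrac12\log d_1+\tfrac32\log\tfrac43-1,\\
\int_{\sqrt{1+d_0^2}}^\infty\frac{(3r^2-2)\,\d r}{(3r-2)(r+1)^2(r-1)}&=-\tfrac12\log d_0+\tfrac{37}{50}\log2+\tfrac6{25}\log3+\tfrac1{20}.
\end{align*}
In the last line $r=\sqrt{1+t^2}$, and all three are evaluated by partial fractions. The cut-offs cancel, and the four contributions add up to the stated value of $I$. Since $I>0$ and $\kappa$ is continuous, the claim about its range follows.
\end{proof}

\section{Above the critical point}\label{sec:sharp}

Now let $0\le\nu<1$. In \eqref{eq:weights} the old boundary loses weight, and the loss is greatest where the weight is concentrated. Let $P_y(x)\asymp y/(x^2+y^2)$ be the Poisson kernel of the circle, so that $P_y*P_{y'}=P_{y+y'}$.

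\begin{proposition}\label{prop:energy}
Almost surely, $\sum_{n\le N}Z_n\,(P_b*h_{n+1})(\theta_{n+1})\lesssim N$.
\end{proposition}

\begin{proof}
Let $E_n$ be the $n$th summand. On $[-\pi,\pi]$ we have $1-J^{\nu-1}\gtrsim bP_b$. So the first integral in \eqref{eq:weights}, with $q=\nu$, is at most $Z_n-bE_n/A$.

For $y\le b$ we have $J(iy)^{\nu-1}\lesssim(y/b)^{1-\nu}$. Subharmonicity and the bound $P_y\lesssim(b/y)P_b$ give $|\Psi_n'(\theta_{n+1}+iy)|^\nu\lesssim(b/y)E_n$. So the range $y\le tb$ contributes $O(t^{1-\nu}bE_n)$ to the second integral. Fix $t>0$ so small that this is at most half of the loss just found.

For $tb\le y\le y_*$, use Koebe's theorem and the bound $\int_0^{y_*}J(iy)^{\nu-1}\,\d y\lesssim b$. With $d_n=b|\Psi_n'(\theta_{n+1}+iy_*)|$, we obtain
\begin{equation}\label{eq:loss}
Z_{n+1}-Z_n\le-bE_n/A+Ab\,(d_n/b)^\nu .
\end{equation}

The point $\Psi_n(\theta_{n+1}+iy_*)$ is the tip of particle $n+1$. By Koebe's theorem, its distance from $K_n$, and hence from all earlier tips, is $\gtrsim d_n$. All the tips lie in a bounded set. So the $m$th largest of the numbers $d_n$ is $O(m^{-1/2})$, and
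\[
\sum_{n\le N}(d_n/b)^\nu\lesssim b^{-\nu}N^{1-\nu/2}\lesssim N .
\]
Summing \eqref{eq:loss} now gives $\sum E_n\lesssim1/b+N\lesssim N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Lemma \ref{lem:sigma}, we may take $\sigma=0$. Let $g_n=P_{b/2}*h_{n+1}$. Taking expectations in Proposition \ref{prop:energy} gives
\[
\E\sum_{n\le N}Z_n\int g_n^2\lesssim N .
\]
Since $Z_n\ge2\pi$ and $\int g_n^2\ge1/2\pi$, both $\E\sum Z_n$ and $\E\sum\int g_n^2$ are $O(N)$. Also $\int\log|\Phi_n'|\ge0$, so Jensen's inequality gives $\int\log g_n\ge\int\log h_{n+1}\ge-2\pi\log Z_n$.

For a measure on $\T\times[0,T]$ with density $g$, let $\mathcal E=\iint(g^2-\log g)$. Put $\mathcal E=\infty$ for all other measures. The integrand is nonnegative, convex and superlinear, so $\mathcal E$ is weakly lower semicontinuous. We have shown that $\mathcal E$ has bounded expectation on the measures $g_{\lfloor t/\cc\rfloor}(\theta)\,\d\theta\,\d t$.

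Tested against a Lipschitz function, this measure differs from the ALE driving measure by $o(1)$ plus a martingale term of variance $O(\cc)$. So the two families have the same subsequential limits. Every such limit has $\mathcal E<\infty$ almost surely, which is the assertion of the theorem.
\end{proof}

\end{document}
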